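\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\noi}{\noindent}
\newcommand{\pf}{\noindent{\bf Proof} }

\title{\Large\bf Chain partitions of prescribed type in the Boolean algebra
and its nonbinary analog}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\em type} of a partition of a poset into chains is the list of sizes of
the chains. In the Boolean algebra $B(n)$ every type is dominated by the list
$\sigma$ of sizes of the Jordan chains of the up operator, and Griggs (1988)
conjectured that every partition of $2^n$ dominated by $\sigma$ is a type. The
best known special case is F\"uredi's conjecture (1985): $B(n)$ can be
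partitioned into $\binom{n}{\lfloor n/2\rfloor}$ chains whose sizes differ by
at most one.

We prove F\"uredi's conjecture for all sufficiently large $n$. More generally,
for large $n$ we prove Griggs' conjecture for every partition whose parts are
at most $cn$, where $c>0$ is a constant. The same results hold for the
nonbinary analog $B_q(n)$ of the Boolean algebra.

The singular values of the up operator are used to find perfect matchings
between random subsets of two ranks. These matchings are then composed in such
a way that the chains remain uniformly distributed in every rank.
\end{abstract}

\section{Introduction}

Symmetric chain decompositions go back to de Bruijn, Tengbergen, and Kruyswijk
{\bf\cite{btk}}. Their linear analogs are Jordan bases for the up operator.
Srinivasan {\bf\cite{s}} gave orthogonal Jordan bases, with explicit singular
values, for the Boolean algebra and two of its $q$-analogs, and used them to
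count spanning trees. Here we apply these singular values to a problem about
the chains themselves: which sizes can the chains of a partition have?

Fix $q\geq 2$. Let $B_q(n)$ be the set of words in $\{0,1,\ldots,q-1\}^n$, with
$x\leq y$ if $y$ agrees with $x$ in every coordinate where $x$ is nonzero. Thus
$B_2(n)$ is the Boolean algebra $B(n)$. The rank of a word is its number of
nonzero letters, and there are $r_h=\binom nh(q-1)^h$ words of rank $h$. Let
$\rho_1\geq\rho_2\geq\cdots\geq\rho_{n+1}$ be the numbers $r_h$ in decreasing
order, and put $w=\rho_1$.

A {\em chain} is a totally ordered subset (it may skip ranks). Suppose that
$B_q(n)$ is partitioned into chains of sizes $\mu_1\geq\mu_2\geq\cdots$. We
call $\mu$ the {\em type} of the chain partition. A chain meets each rank at
most once, so
\begin{equation}\label{adm}
\sum_i\min\{\mu_i,j\}\;\geq\;\rho_1+\cdots+\rho_j,\qquad 1\leq j\leq n+1.
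\end{equation}
Call a partition $\mu$ of the integer $q^n$ {\em admissible} if it satisfies
(\ref{adm}). Equivalently, $\mu$ is {\em dominated} by the conjugate $\sigma$ of
$\rho$, i.e., $\mu_1+\cdots+\mu_i\leq\sigma_1+\cdots+\sigma_i$ for all $i$. An
admissible partition has at least $w$ parts.

For $q=2$, $\sigma$ is both the type of a symmetric chain decomposition and the
Jordan type of the up operator. Griggs {\bf\cite{g}} conjectured that every
admissible partition of $2^n$ is the type of a chain partition of $B(n)$. The
case of $w$ parts that are as equal as possible had been asked earlier by
F\"uredi {\bf\cite{f}}. Our results are as follows.

\begin{thm}\label{main}
For every $q\geq2$ there are $c>0$ and $n_0$ such that, for $n\geq n_0$, every
admissible partition $\mu$ of $q^n$ with $\mu_1\leq cn$ is the type of a chain
partition of $B_q(n)$.
\end{thm}

The average size of a chain in a partition into $w$ chains is
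$q^n/w\sim\sqrt{2\pi(q-1)n}/q$, which is far below $cn$. We obtain the
following consequences.

\begin{cor}\label{fur}
Let $q\geq2$ and let $n$ be sufficiently large.

\noi (i) For every $m$ with $w\leq m\leq q^n$, there is a partition of $B_q(n)$
into $m$ chains whose sizes differ by at most one. In particular, F\"uredi's
conjecture holds for all sufficiently large $n$.

\noi (ii) Every partition of $q^n$ into parts of size at most $q^n/w$ is the
type of a chain partition of $B_q(n)$.
\end{cor}

\noi{\bf Remark} We do not prove Griggs' conjecture for partitions with a part
larger than $cn$, and we prove neither conjecture for small $n$. Our $c$ is
very small and our $n_0$ is very large.

\medskip
\noi{\bf Background and motivation} Earlier work on F\"uredi's conjecture gave
approximate solutions. Hsu, Logan, Shahriari, and Towse
{\bf\cite{hlst1,hlst2}} partitioned $B(n)$ into $w$ chains of sizes between
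about $\frac12\sqrt n$ and $O(\sqrt{n\log n})$. Tomon {\bf\cite{t1}} obtained
sizes between $0.8\sqrt n$ and $O(\sqrt n)$. The closest result known to us is
that of Sudakov, Tomon, and Wagner {\bf\cite{stw}}, who found $w$ chains of
which all but a proportion $o(1)$ have size $(1+o(1))\sqrt{\pi n/2}$. For the
vector space analog of $B(n)$, whose rank numbers grow rapidly, the analog of
F\"uredi's conjecture was proved by Hsu, Logan, and Shahriari {\bf\cite{hls}}.

Answering questions of Sands and Griggs, Lonc {\bf\cite{l}} showed that, for
fixed $k$ and large $n$, there is a partition of $B(n)$ into chains all but at
most one of which have size $k$. Tomon {\bf\cite{t2}} proved this for
$n>500k^2$. Corollary \ref{fur}(ii) gives it for all
$k\leq 2^n/w\sim\sqrt{\pi n/2}$. This range is asymptotically best possible, as
at least $w$ chains are needed.

Our proof has three parts.

(i) {\em Matchings between random subsets:} Two adjacent ranks near the largest
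one still have a perfect matching after a small random part of each is deleted,
provided equally many elements remain. Much sparser random subsets can be
matched if their ranks are far apart. These facts are stated in Section 2 and
derived from the singular values in Section 5. Matchings between distant ranks
are also used in {\bf\cite{stw}} to lengthen short chains. Our use of short
cycles to compare cuts is in the spirit of the path comparison method
{\bf\cite{ds}}.

(ii) {\em Chains with prescribed ranksets:} The {\em rankset} of a chain is the
set of ranks it meets. We fix all the ranksets in advance and build the chains
one rank at a time. Each matching is chosen as a function of two sets only,
without regard to which chain occupies which element. As a result the
assignment of chains to the elements of each rank is exactly uniform, and (i)
can be applied again at the next rank with no accumulation of error. This is
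carried out in Section 3.

(iii) {\em Choice of the ranksets:} Part (ii) requires that few chains make a
short jump at any given place. In Section 4 we find such ranksets by writing
$\mu$ as an average of elementary transfers and treating each transfer by a
cyclic arrangement, reminiscent of McNaughton's wrap-around rule
{\bf\cite{m}}.

\section{Matchings between random subsets of two ranks}

Throughout, $q$ is fixed, $n$ is sufficiently large, and implied constants may
depend on $q$. Write $P_h$ for the set of words of rank $h$. Put
$$h^*=\frac{(q-1)n}{q},\qquad \beta=(8q)^{-300},\qquad\gamma=\frac{\beta}{50},
\qquad\eps=\Big(\frac{\gamma}{5}\Big)^2,\qquad c=\frac{\eps}{12q}.$$
Let $I$ be the set of ranks $h$ with $|h-h^*|\leq 2cn$. Call $h$ {\em central}
if $|h-h^*|\leq4cn$.

An element of $P_h$ is covered by $(q-1)(n-h)$ elements and an element of
$P_{h+1}$ covers $h+1$ elements. The ratio $r_{h+1}/r_h=(q-1)(n-h)/(h+1)$
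decreases with $h$. So the sequence $(r_h)$ is unimodal, and it has a maximum
within distance 1 of $h^*$. For central $h$, both $(q-1)(n-h)$ and $h+1$ lie
between $(1-\eps/2)h^*$ and $(1+\eps/2)h^*$. Hence
\begin{equation}\label{ratio}
\min\{r_h,r_{h+1}\}\;\geq\;(1-\eps)\max\{r_h,r_{h+1}\}\qquad(h\mbox{ central}).
\end{equation}

The comparability graph between two ranks $P_h$ and $P_k$ is regular on each
side. Let $p(h,k)$ be its edge density. The degree $p(h,k)r_k$ of an element of
$P_h$ is $\binom{n-h}{n-k}(q-1)^{k-h}$ if $h<k$ and $\binom hk$ if $h>k$. Thus,
for fixed $s\geq1$,
\begin{equation}\label{deg}
p(h,k)\,r_k=\Omega(n^s)\qquad(k\mbox{ central},\ |h-k|\geq s).
\end{equation}

Let $X,Y$ be nonempty subsets of $B_q(n)$. A {\em matching} from $X$ to $Y$ is
a bijection $M:X\rightarrow Y$ with $x\leq M(x)$ for all $x$. Write
$X\preceq Y$ if there is a random pair $(x,y)$ such that $x$ is uniform in $X$,
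$y$ is uniform in $Y$, and always $x\leq y$. The relation $\preceq$ is
transitive. By regularity, $P_k\preceq Y$ if $Y$ is a union of ranks $\geq k$,
and $X\preceq P_k$ if $X$ is a union of ranks $\leq k$. If $X\preceq Y$ and
$|X|=|Y|$, then Birkhoff's theorem on doubly stochastic matrices gives a
matching from $X$ to $Y$.

A {\em uniform subset} of a finite set is a random subset, of a nonrandom size,
that is equally likely to be any subset of that size. Uniform injections and
bijections are defined likewise. In the next two theorems the random subsets
are {\em not} assumed to be independent. The proofs are in Section 5.

\begin{thm}\label{near}
Let $h$ be central, and let $X\subseteq P_h$ and $Y\subseteq P_{h+1}$ be uniform
subsets with $|X|=|Y|\geq(1-\beta)\max\{r_h,r_{h+1}\}$. With probability at
least $1-2^{-n}$ there is a matching from $X$ to $Y$.
\end{thm}

\begin{thm}\label{far}
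Let $0<k<n$. Let $X$ be the union of nonempty uniform subsets
$X_h\subseteq P_h$, where $h$ runs over a nonempty set $H$ of ranks, and suppose
that $|X|\,p(h,k)\geq n^9$ for all $h\in H$.

\noi (i) If $h<k$ for all $h\in H$, then $X\preceq P_{k+1}$ with probability at
least $1-2^{-n}$.

\noi (ii) If $h>k$ for all $h\in H$, then $P_{k-1}\preceq X$ with probability at
least $1-2^{-n}$.
\end{thm}

\section{Chains with prescribed ranksets}

Let $(R_i)$ be a finite family of subsets of $I$, with repetitions allowed. A
{\em link} of $R_i$ is a pair $h<k$ of consecutive elements of $R_i$. Put
$$C_h=\{i:h\in R_i\},\qquad C_{hk}=\{i:(h,k)\mbox{ is a link of }R_i\}.$$
We call the family a {\em plan} if $|C_h|=r_h$ for all $h\in I$ and
\begin{equation}\label{short}
|C_{hk}|\leq\gamma\min\{r_h,r_k\}\qquad\mbox{whenever }2\leq k-h\leq25.
\end{equation}

\begin{thm}\label{plan}
For every plan $(R_i)$ there are random bijections $\pi_h:C_h\rightarrow P_h$,
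$h\in I$, such that

\noi (i) Each $\pi_h$ is uniform.

\noi (ii) With probability $1-o(1)$, $\{\pi_h(i):h\in R_i\}$ is a chain for every
$i$.
\end{thm}

We first show how to move a uniform injection from one rank to a higher one.

\begin{lemma}\label{move}
Let $h<k$ lie in $I$. Let $A\subseteq P_h$ and $B\subseteq P_k$ be uniform
subsets with $|A|\geq(1-25\gamma)r_h$ and $|B|\geq(1-25\gamma)r_k$, both
determined by a random variable $F$. Let $C$ be a finite set and suppose that,
given $F$, the injection $\xi:C\rightarrow A$ is uniform. Assume either that
$k=h+1$ and $|C|\leq|B|$, or that $|C|\leq\gamma\min\{r_h,r_k\}$.

Then from $F$, $\xi$, and fresh independent randomness we can construct an
injection $\zeta:C\rightarrow B$ that is uniform given $F$ and that, with
probability at least $1-n2^{-n}$, satisfies $\xi(i)\leq\zeta(i)$ for all $i$.
\end{lemma}

\pf First let $k=h+1$ and put $m=\min\{|A|,|B|\}\geq|C|$. Choose $X$ uniformly
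among the $m$-sets with $\xi(C)\subseteq X\subseteq A$, and independently choose
a uniform $m$-subset $Y$ of $B$. Fix in advance, for each possible pair
$(X,Y)$, a bijection $M_{X,Y}:X\rightarrow Y$ that is a matching whenever a
matching exists. Set $\zeta=M_{X,Y}\circ\xi$.

By symmetry, given $F$ the set $X$ is uniform in $A$, and given $F,X,Y$ the map
$\xi$ is a uniform injection into $X$. Hence, given $F,X,Y$, the map $\zeta$ is a
uniform injection into $Y$. So given $F$ it is a uniform injection into $B$.
Unconditionally, $X$ and $Y$ are uniform subsets of $P_h$ and $P_{h+1}$, and by
(\ref{ratio})
$$m\geq(1-25\gamma)(1-\eps)\max\{r_h,r_{h+1}\}\geq(1-\beta)\max\{r_h,r_{h+1}\}.$$
By Theorem \ref{near}, $M_{X,Y}$ is a matching with probability at least
$1-2^{-n}$.

For $k>h+1$ apply this step successively along $A,P_{h+1},\ldots,P_{k-1},B$. By
unimodality each of these sets has at least $|C|$ elements. $\Box$

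\medskip
\pf ({\em of Theorem \ref{plan}}) Call a class $C_{hk}$ {\em heavy} if
$k-h\geq26$ and $|C_{hk}|\geq n^{-2}\min\{r_h,r_k\}$. Call it {\em light} if
$k-h\geq2$ and it is not heavy. A light class has size at most
$\gamma\min\{r_h,r_k\}$. The light classes starting at a given rank $h$ have
total size at most $(24\gamma+1/n)r_h\leq25\gamma r_h$, and so do those ending
at $h$.

We define the $\pi_k$ in increasing order of $k$, and each $\pi_k$ one class at
a time. A class $C_{hl}$ is {\em pending} if $\pi_h$ is complete and $\pi_l$ has
not yet been defined on $C_{hl}$. Its {\em map} is the restriction of $\pi_h$ to
$C_{hl}$. While we work at rank $k$, the {\em state} consists of the following
injections:
\begin{itemize}
\item for each $h<k$, the restriction of $\pi_h$ to the union of the pending
classes $C_{hl}$ that are not heavy;
\item the part of $\pi_k$ defined so far.
\end{itemize}
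Order the heavy classes $C_{hl}$ lexicographically by $(h,l)$. We maintain two
properties.

\smallskip
(I) The injections forming the state are independent and uniform.

(II) The map of each pending heavy class is a uniform bijection onto its image,
given that image, the state, and the maps of all later pending heavy classes.

\smallskip
\noi Property (II) is preserved whenever the new state is a function of the old
state and fresh randomness. The work at rank $k$ has three steps. We write $B$
for the currently unused part of $P_k$.

\smallskip
{\em Step 1.} Treat the light classes $C_{hk}$ one by one, and after them the
class $C_{k-1,k}$. When $C_{hk}$ is treated, let $\xi$ be its map and $F$ the
rest of the state. Let $A$ be the complement in $P_h$ of the images of the other
pending classes that start at $h$ and are not heavy. These classes are all
light, and so are those already placed in $P_k$. By (I) the hypotheses of Lemma
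\ref{move} hold, and we define $\pi_k=\zeta$ on $C_{hk}$. The new state is
$(F,\zeta)$. Property (I) is preserved by the lemma, and (II) by the
observation above.

\smallskip
{\em Step 2.} Treat the heavy classes $C_{hk}$ one by one. Let $\chi$ be the map
of $C_{hk}$ and $X$ its image. Choose a uniform subset $Y$ of $B$ with
$|Y|=|X|$. Define $\pi_k$ on $C_{hk}$ to be $\zeta=M_{X,Y}\circ\chi$, where
again $M_{X,Y}$ is a bijection depending only on $(X,Y)$ that is a matching
whenever one exists.

By (II), given the old state, $X$, $Y$, and the maps of the later pending heavy
classes, $\zeta$ is a uniform bijection onto $Y$. So, given the old state and
these later maps, $\zeta$ is a uniform injection into $B$. This proves (I). It
also shows that, given the old state, $\zeta$ is independent of the later maps,
which proves (II) for the later classes. For an earlier class, the new state is
a function of the old state, $\chi$, and fresh randomness. The old state and
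$\chi$ were already conditioned on in (II), so (II) continues to hold.

\smallskip
{\em Step 3.} The remaining $i\in C_k$ are those with $k=\min R_i$. Map them onto
$B$ by a uniform bijection. By (I), $\pi_k$ is now uniform and independent of
the rest of the state. Pass to rank $k+1$. Then (I) holds, and (II) holds for the
heavy classes starting at $k$. It persists for the older heavy classes, since
the new state and the new heavy maps are functions of the old state.

\smallskip
This completes the construction and proves (i). For (ii) we must show that, with
probability $1-o(1)$, $\pi_h(i)\leq\pi_k(i)$ for all $h,k$ and all
$i\in C_{hk}$. There are at most $n^2$ classes, and a class treated in Step 1
fails with probability at most $n2^{-n}$.

Let $C_{hk}$ be heavy. By (i), $X=\pi_h(C_{hk})$ and $Y=\pi_k(C_{hk})$ are
uniform subsets. Let $g=h+13$ if $r_h\leq r_k$, and $g=k-13$ otherwise. Then
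$h+13\leq g\leq k-13$, and $r_{g\pm1}\leq2\min\{r_h,r_k\}$ by (\ref{ratio}).
By (\ref{deg}) with $s=12$, both $|X|\,p(h,g-1)$ and $|Y|\,p(k,g+1)$ are
$\Omega(n^{10})$. Theorem \ref{far} gives $X\preceq P_g\preceq Y$ with
probability at least $1-2^{1-n}$, and then $M_{X,Y}$ is a matching. A union
bound finishes the proof. $\Box$

\section{Chain partitions of $B_q(n)$}

We now construct plans and deduce Theorem \ref{main}. Put $J=|I|$. By
unimodality we can list $I$ as $h_1,\ldots,h_J$ so that the numbers
$s_j=r_{h_j}$ are nonincreasing and each $I_b=\{h_1,\ldots,h_b\}$ is an
interval. Set $I_0=\emptyset$, $s_{J+1}=0$, and $e_b=s_b-s_{b+1}$. Since
$h_{b+1}$ is adjacent to a member of $I_b$, (\ref{ratio}) gives
\begin{equation}\label{eb}
e_b\leq\eps s_b,\qquad1\leq b<J.
\end{equation}

\begin{lemma}\label{design}
Let $\nu$ be a partition of $s_1+\cdots+s_J$ into parts of size at most $cn$,
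such that
\begin{equation}\label{admI}
\sum_i\min\{\nu_i,j\}\;\geq\;s_1+\cdots+s_j,\qquad1\leq j\leq J.
\end{equation}
Then there is a plan $(R_i)$ with $|R_i|=\nu_i$ for all $i$.
\end{lemma}

\pf We construct a weighted family of sets, bound its short links, and then
round the weights.

\smallskip
(i) {\em A weighted family.} By (\ref{admI}), $\nu$ is dominated by the
partition with $e_b$ parts equal to $b$, $1\leq b\leq J$. Pad the latter with
zeros to the length of $\nu$. By the theorem of Hardy, Littlewood, and P\'olya
{\bf\cite{hlp}}, $\nu$ is its image under a doubly stochastic matrix. So for
each $i$ there is a probability distribution on $\{0,\ldots,J\}$ with mean
$\nu_i$, and these distributions together give mass $e_b$ to each $b\geq1$.

A distribution with integer mean $a$ is a mixture of the point mass at $a$ and
of distributions with mean $a$ on two points $b<a<b'$. Decompose all our
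distributions in this way. Let $\omega(a)$ be the total weight of the point mass
at $a$, and let $(b'-b)\,\omega(a,b,b')$ be the total weight of the distribution
on $\{b,b'\}$ with mean $a$. Counting the mass at $j\geq1$ gives
\begin{equation}\label{mass}
\omega(j)+\sum_{a,b'}(b'-a)\,\omega(a,j,b')+\sum_{a,b}(a-b)\,\omega(a,b,j)=e_j.
\end{equation}

Give the set $I_a$ weight $\omega(a)$. For each triple $(a,b,b')$ arrange
$I_{b'}\setminus I_b$ on a circle in increasing order. For each of the $b'-b$
arcs $\Gamma$ of $a-b$ consecutive elements, give the set $I_b\cup\Gamma$ weight
$\omega(a,b,b')$. The sets of size $a$ then have total weight equal to the
number of parts of $\nu$ equal to $a$. Every point of the circle lies in $a-b$
of the arcs. So the sets containing $h_j$ have total weight
$$\sum_{a\geq j}\omega(a)+\sum_{b\geq j}(b'-b)\,\omega(a,b,b')
+\sum_{b<j\leq b'}(a-b)\,\omega(a,b,b')=e_j+\cdots+e_J=s_j,$$
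where the last two sums on the left run over triples and we have used
(\ref{mass}).

\smallskip
(ii) {\em Short links.} Fix $h,k\in I$ with $2\leq k-h\leq25$. No interval $I_a$
has the link $(h,k)$. Suppose that $I_b\cup\Gamma$ has it. Then $h+1,\ldots,k-1$
lie in the complementary arc $\Gamma'$, which has $b'-a$ elements. Since $I_b$ is
an interval, at least one of $h,k$ lies outside it. If $h\notin I_b$ then
$\Gamma'$ begins at $h+1$, and if $k\notin I_b$ then $\Gamma'$ ends at $k-1$.
Hence each triple contributes at most one set with the link $(h,k)$.

If $h\in I_b$ then $h+1\notin I_b$. The sum of $e_b$ over all $b$ with these two
properties is $\max\{r_h-r_{h+1},0\}\leq\eps r_h$. By (\ref{mass}), the triples
with $h\in I_b$ contribute weight at most $\eps r_h$. Likewise those with
$k\in I_b$ contribute at most $\eps r_k$.

In the remaining case $\Gamma'=\{h+1,\ldots,k-1\}$. So $b'-a\leq24$, and
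$b'\leq cn+24<J$. Write $h=h_j$, so that $b<j\leq b'$, and put $L=\eps^{-1/2}$.
By (\ref{mass}), the triples with $a-b\geq L$ contribute at most
$(e_j+\cdots+e_J)/L=r_h/L$. Those with $a-b<L$ have $j\leq b'<j+L+24$, so by
(\ref{mass}) and (\ref{eb}) they contribute at most $(L+25)\eps r_h$.

Using (\ref{ratio}), the total weight of the sets with the link $(h,k)$ is at
most
$$\eps(r_h+r_k)+(2\sqrt\eps+25\eps)r_h\;\leq\;4\sqrt\eps\,\min\{r_h,r_k\}
\;=\;\tfrac45\gamma\min\{r_h,r_k\}.$$

(iii) {\em Rounding.} The weighted family has $O(n^4)$ sets. Take
$\lfloor x\rfloor$ copies of each set of weight $x$, and consider the leftover
weights $x-\lfloor x\rfloor$. Their sum $m_a$ over the sets of size $a$ is an
integer, and so is their sum over the sets containing a given $h$. Form a matrix
with columns indexed by $I$ that has, for each $a$, $m_a$ rows equal to the
average of the indicator vectors of the sets of size $a$, taken with the
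leftover weights. Its entries lie in $[0,1]$, and its row and column sums are
integers. By the integrality of network flows there is a 0-1 matrix with the
same row and column sums. Adjoin its rows, as subsets of $I$, to the family.

The sets now have sizes $\nu_i$, and each $h\in I$ lies in $r_h$ of them. Only
$O(n^4)$ sets were adjoined, while $r_h$ is exponentially large for $h\in I$.
So (\ref{short}) holds. $\Box$

\medskip
\pf ({\em of Theorem \ref{main}}) Let $T^+$ and $T^-$ be the unions of the ranks
above and below $I$, and put $t=|T^+|+|T^-|$. We shorten $t$ chains by one
element each, partition the ranks in $I$, and then use $T^+\cup T^-$ to restore
the missing elements.

Let $j\leq cn$. By unimodality, $\rho_j\geq r_h$ whenever $|h-h^*|\geq cn+1$. At
such ranks, each further step away from $h^*$ multiplies $r_h$ by at most a
constant less than 1. Hence $t/\rho_j$ is exponentially small. In particular,
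\begin{equation}\label{tail}
s_j=\rho_j\geq nt,\qquad1\leq j\leq cn,
\end{equation}
and $\mu$ has at least $\rho_1\geq2t$ parts.

If $\mu_t\geq2$, mark the first $t$ parts of $\mu$. If $\mu_t=1$, mark the last
$t$ parts. Let $\nu$ be obtained by subtracting 1 from each marked part and
discarding zeros. We check (\ref{admI}).
\begin{itemize}
\item If $j<\mu_t$, its left side is the same for $\nu$ as for $\mu$, and we use
(\ref{adm}) and (\ref{tail}).
\item If $\mu_t\leq j<\mu_1$, fewer than $t$ parts exceed $j$. So the left side
is at least $s_1+\cdots+s_J-nt$, and $nt\leq s_{j+1}$ by (\ref{tail}).
\item If $j\geq\mu_1$, the left side is $s_1+\cdots+s_J$.
\end{itemize}
Take the plan $(R_i)$ given by Lemma \ref{design} and the bijections $\pi_h$
given by Theorem \ref{plan}. With probability $1-o(1)$ they partition
$\bigcup_{h\in I}P_h$ into chains of sizes $\nu_i$. If $\mu_t=1$, we add the
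elements of $T^+\cup T^-$ as chains of size 1 and are done.

Let $\mu_t\geq2$. Split the marked indices into fixed sets $D^+$ and $D^-$ of
sizes $|T^+|$ and $|T^-|$. Put $g=\max I$ and $r=r_{g-9}$. Let $T_1$ be the union
of the ranks $g+1,\ldots,g+10$, and let $T_2=T^+\setminus T_1$. Then
$|T_1|\leq10r$, and at most $10r$ indices have $\max R_i>g-10$. By
(\ref{ratio}),
$$|D^+|\geq r_{g+1}+\cdots+r_{g+30}\geq20r.$$
So we can split $D^+$ into sets $D_1,D_2$ of sizes $|T_1|,|T_2|$, depending only
on the plan, with $\max R_i\leq g-10$ for all $i\in D_1$.

For $l=1,2$ let $X^{(l)}$ be the set of top elements $\pi_{\max R_i}(i)$,
$i\in D_l$. By Theorem \ref{plan}(i), $X^{(l)}$ meets each rank in a uniform
subset. Take $k=g$ if $l=1$ and $k=g+10$ if $l=2$. The elements of $X^{(l)}$ have
rank at most $k-10$, and $|X^{(l)}|=|T_l|\geq r_{k+1}\geq r_k/2$. By (\ref{deg})
with $s=10$, Theorem \ref{far}(i) applies. With probability $1-o(1)$ we get
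$$X^{(l)}\preceq P_{k+1}\preceq T_l,$$
and hence a matching from $X^{(l)}$ to $T_l$. These two matchings add one element
of $T^+$ to the top of each chain indexed by $D^+$, and they use all of $T^+$.

The same argument at the lower end of $I$, with Theorem \ref{far}(ii), adds the
elements of $T^-$ to the bottoms of the chains indexed by $D^-$. All the
required events occur together with probability $1-o(1)$. The resulting chain
partition has type $\mu$. $\Box$

\medskip
\pf ({\em of Corollary \ref{fur}}) In both cases the parts are $O(\sqrt n)$, so
only admissibility has to be checked. The partition $\sigma$ has $w$ parts. For
(i), the partition of $q^n$ into $m$ parts differing by at most one is dominated
by every partition of $q^n$ with at most $m$ parts. For (ii), the $i$ largest
parts of $\sigma$ sum to at least $\min\{i,w\}\,q^n/w$. $\Box$

\section{Singular values and Hall's condition}

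It remains to prove Theorems \ref{near} and \ref{far}. The {\em up operator} $U$
acts on functions on $B_q(n)$ by $(Uf)(y)=\sum_x f(x)$, summed over the $x$
covered by $y$. We use the following result, which is part of Theorem 2.2 of
{\bf\cite{s}}.

\begin{thm}\label{sv}
The space of functions on $B_q(n)$ has a basis, orthogonal for the standard
inner product, that is a disjoint union of sequences $(x_k,\ldots,x_{n+l-k})$
with $\max\{0,2k-n\}\leq l\leq k$. Here $x_u$ is supported on $P_u$,
$Ux_{n+l-k}=0$, and for $k\leq u<n+l-k$
$$Ux_u=x_{u+1},\qquad\frac{\|x_{u+1}\|}{\|x_u\|}=\sqrt{(q-1)(u+1-k)(n+l-k-u)}.$$
\end{thm}

For $0\leq h<n$ let $G_h$ be the bipartite graph of cover relations between
$P_h$ and $P_{h+1}$. If $f$ is a real function on one side of $G_h$, let $Wf$ be
the function on the other side whose value at $v$ is the average of $f$ over the
neighbours of $v$. For a set $Q$ of vertices of $G_h$, let
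$\langle f,1_Q\rangle$ be the average of $f1_Q$ over the side on which $f$ is
defined. A {\em boundary edge} of $Q$ is an edge with exactly one end in $Q$. Let
$\partial Q$ be the proportion of edges of $G_h$ that are boundary edges.

\begin{lemma}\label{cut}
If $f$ has mean zero on one side of $G_h$, then for every $Q$
$$|\langle f,1_Q\rangle|\leq\partial Q\,\sum_{j\geq0}\|W^jf\|_\infty,
\qquad\mbox{and}\qquad\sum_{j\geq0}\|W^jf\|_\infty\leq qn^2\|f\|_\infty.$$
\end{lemma}

\pf In Theorem \ref{sv} exactly one sequence starts at rank 0, and its members
are constant on their ranks. The other basis vectors of rank $h$ span the
functions of mean zero on $P_h$. The operator $U$ maps them to orthogonal
vectors and multiplies their lengths by at most $\sqrt{(q-1)h(n-h)}$. On $P_h$
we have $W=U/(h+1)$. Let $\|\cdot\|_2$ denote the root mean square on a side.
For $f$ of mean zero on $P_h$ we get
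$$\|Wf\|_2^2\leq\frac{r_h}{r_{h+1}}\cdot\frac{(q-1)h(n-h)}{(h+1)^2}\,\|f\|_2^2
=\frac{h}{h+1}\|f\|_2^2\leq e^{-1/n}\|f\|_2^2.$$
Taking adjoints gives the same bound on $P_{h+1}$. As $W$ preserves means and
does not increase the supremum norm,
$$\|W^jf\|_\infty\leq\min\{1,\;q^{n/2}e^{-j/(2n)}\}\,\|f\|_\infty.$$
The sum of these coefficients is at most $n^2\ln q+2n+2\leq qn^2$. This proves
the second inequality.

Let $(v,v')$ be a uniform edge with $v$ on the side of $f$. Then
$$|\langle f,1_Q\rangle-\langle Wf,1_Q\rangle|
=\big|\E\big[f(v)\,(1_Q(v)-1_Q(v'))\big]\big|\leq\|f\|_\infty\,\partial Q.$$
Apply this to each $W^jf$ and sum. Since $W^jf\rightarrow0$, the first
inequality follows. $\Box$

\medskip
\pf ({\em of Theorem \ref{far}}) We prove (i); reversing the order throughout
proves (ii). Choose $x$ uniformly in $X$, and then $y$ uniformly among the
elements of $P_k$ above $x$. Relative to the uniform distribution on $P_k$, the
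density of $y$ is
$$\varphi(y)=\sum_{h\in H}\frac{N_h(y)}{|X|\,p(h,k)},$$
where $N_h(y)$ is the number of elements of $X_h$ below $y$. The variable
$N_h(y)$ is hypergeometric with mean $|X_h|\,p(h,k)$, so $\varphi(y)$ has
expectation 1.

If $N$ is hypergeometric with mean at most $\Lambda$ and $0<\delta\leq1$, then
$\Pr(|N-\E N|\geq\delta\Lambda)\leq2e^{-\delta^2\Lambda/3}$ (Theorems 2.1 and
2.10 of {\bf\cite{jlr}}). Take $\Lambda=|X|\,p(h,k)\geq n^9$ and
$\delta=1/(qn^3)$, and sum over $h$ and $y$. With probability at least
$1-2^{-n}$ we obtain $\|\varphi-1\|_\infty\leq1/(qn^2)$.

Assume this. Let $S\subseteq P_k$, let $S'$ be its neighbourhood in $P_{k+1}$, and
put $Q=S\cup S'$. Counting edges and applying Lemma \ref{cut} to $\varphi-1$ gives
$$\frac{|S'|}{r_{k+1}}=\frac{|S|}{r_k}+\partial Q
\geq\frac{|S|}{r_k}+\langle\varphi-1,1_Q\rangle=\Pr(y\in S).$$
By the weighted form of Hall's theorem, $y$ can be coupled with a uniform
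element of $P_{k+1}$ that covers it. Hence $X\preceq P_{k+1}$. $\Box$

\medskip
\pf ({\em of Theorem \ref{near}}) We work in $G_h$. Put $d=(1-\eps/2)h^*$, so that
$n/3\leq d\leq n$ and all degrees lie between $d$ and $1.1d$. Put $\eta=1/100$ and
$$Z=(P_h\setminus X)\cup(P_{h+1}\setminus Y),\qquad\theta=\frac{|X|}{r_h},
\qquad\theta'=\frac{|Y|}{r_{h+1}}.$$
Let $f=1_X-\theta$ on $P_h$ and $g=1_Y-\theta'$ on $P_{h+1}$. Both have mean zero.

\smallskip
(i) We claim that the following hold with probability at least $1-2^{-n}$.

\smallskip
(a) Every vertex has at most a proportion $\eta$ of its neighbours in $Z$.

(b) $\sum_{j\geq1}\|W^jf\|_\infty\leq2\eta$ and
$\sum_{j\geq1}\|W^jg\|_\infty\leq2\eta$.

\smallskip
Any $s$ given vertices on one side all lie in $Z$ with probability at most
$\beta^s$. So (a) fails with probability at most
$q^n2^{1.1n}\beta^{n/300}=2^{-1.9n}$.

Let $W^j(v,x)$ be the $j$-step transition probability of the simple random walk
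on $G_h$. A closed walk of length $2j$ changes each coordinate an even number of
times. So at most $(2j-1)!!\,n^jq^{2j}$ such walks start at $v$, and each has
probability at most $d^{-2j}$. By reversibility, for fixed $j$,
$$\sum_xW^j(v,x)^2\leq1.1\,W^{2j}(v,v)=O(n^{-j}).$$
The law of $X$ is obtained by selecting each element of $P_h$ independently with
probability $\theta$ and conditioning on the most likely size, an event of
probability at least $1/(r_h+1)$. Hoeffding's inequality {\bf\cite{h}}, applied
to $W^jf(v)=\sum_xW^j(v,x)f(x)$, therefore gives
$$\Pr\big(|W^jf(v)|>n^{3/4-j/2}\big)\leq2(r_h+1)\,e^{-\Omega(n^{3/2})}.$$
Hence, with probability $1-e^{-\Omega(n^{3/2})}$, we have
$\|W^2f\|_\infty\leq n^{-1/4}$ and $\|W^6f\|_\infty\leq n^{-9/4}$.

The value $Wf(y)$ is $1-\theta$ minus the proportion of the neighbours of $y$
that lie in $Z$. Under (a) this gives $\|Wf\|_\infty\leq\eta$. Applying Lemma
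\ref{cut} to $W^6f$, we get
$$\sum_{j\geq1}\|W^jf\|_\infty\leq\eta+4n^{-1/4}+qn^2\cdot n^{-9/4}\leq2\eta.$$
The same argument applies to $g$, and the claim follows.

\smallskip
(ii) Assume (a) and (b). Let $S\subseteq X$, and let $T$ be the set of its
neighbours in $Y$. By Hall's theorem it is enough to show that $|T|\geq|S|$.
Among the vertex sets $Q$ with $Q\setminus Z=S\cup T$, choose one with the fewest
boundary edges. We claim that at most a proportion $15\eta$ of its boundary edges
meet $Z$.

Let $\delta(z)$ be the number of boundary edges at $z\in Z$. By the choice of $Q$,
it is at most half the degree of $z$. Every interval of $B_q(n)$ from rank $h-1$
to rank $h+2$ is isomorphic to $B(3)$. Its two middle ranks form a 6-cycle in
$G_h$, which we call a {\em hexagon}. We count the triples $(z,K,e)$ in which $K$
is a hexagon, $z\in Z$ is a vertex of $K$, and $e$ is a boundary edge of $Q$ that
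lies in $K$ and does not contain $z$.

At $z$ there are at least $\delta(z)(d/2-q)$ pairs consisting of a boundary edge
and a nonboundary edge that change different coordinates. Such a pair lies in $h$
hexagons if $z\in P_h$, and in $(q-1)(n-h-1)$ hexagons if $z\in P_{h+1}$. Both
numbers are at least $d-q$. A cycle has an even number of boundary edges, so each
of these hexagons has a boundary edge not containing $z$. Thus there are at least
$\frac13d^2\sum_{z\in Z}\delta(z)$ triples.

On the other hand, a hexagon is determined by any three consecutive edges. So a
triple with a given $e$ is determined by a path $v_0v_1v_2v_3$ with $e=v_0v_1$,
together with a choice of $z\in\{v_2,v_3\}$. By (a) there are at most
$4\eta(1.1d)^2\leq5\eta d^2$ possibilities. Hence $\sum_{z\in Z}\delta(z)$ is at
most $15\eta$ times the number of boundary edges, which proves the claim.

\smallskip
(iii) Let $(x,y)$ be a uniform edge with $x\in P_h$, and put
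$$\kappa(x,y)=\theta\theta'+\theta g(y)+\theta'f(x)
=\theta1_Y(y)+\theta'1_X(x)-\theta\theta'.$$
Since $|X|=|Y|$, we have
\begin{eqnarray*}
\frac{|X|\,(|T|-|S|)}{r_hr_{h+1}}
&=&\theta\,\E\big[(\theta'+g(y))1_Q(y)\big]
-\theta'\,\E\big[(\theta+f(x))1_Q(x)\big]\\
&=&\E\big[\kappa(x,y)\,(1_Q(y)-1_Q(x))\big]
+\theta\langle Wg,1_Q\rangle-\theta'\langle Wf,1_Q\rangle.
\end{eqnarray*}
Always $|\kappa|\leq1$. On a boundary edge that avoids $Z$ we have
$\kappa=1-(1-\theta)(1-\theta')\geq1-\eta^2$, and $1_Q(y)-1_Q(x)=1$ by the
definition of $T$. By (b) and Lemma \ref{cut}, each of the last two terms has
absolute value at most $2\eta\,\partial Q$. Using (ii), the right side is at least
$$\big((1-\eta^2)(1-15\eta)-15\eta-4\eta\big)\,\partial Q\;\geq\;0.$$
So $|T|\geq|S|$, as required. $\Box$

\medskip
\noi{\bf Remark} The restriction $\mu_1\leq cn$ in Theorem \ref{main} comes from
the assumption in Theorem \ref{near} that $h$ is central. For $q=2$ and
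$h=2n/3$, say, a uniform subset of $P_h$ of size $r_{h+1}$ has density about
$1/2$. The expected number of elements of $P_{h+1}$ that cover none of its
members is then exponentially large. The remaining cases of Griggs' conjecture
appear to need a different construction in these outer ranks.

\end{document}
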